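\documentclass[11pt,twoside,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\rn{{\mathbb R^n}}
\def\cc{{\mathbb C}}
\def\nn{{\mathbb N}}
\def\ch{{\mathcal H}}
\def\ba{{\mathbf a}}
\def\bb{{\mathbf b}}
\def\ls{\lesssim}
\def\ez{\varepsilon}
\def\p{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{\bf\Large Removable Sets for Lipschitz $p$-Harmonic Functions:
Nonlinear Versions of the Denjoy and the Vitushkin Conjectures
\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 35J92; Secondary 35B60, 28A75, 42B25, 30C62.
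\endgraf {\it Key words and phrases.} $p$-harmonic function, removable set,
rectifiability, area integral, conservation law, quasiregular mapping.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{12cm}
{\small {\bf Abstract}\quad
Let $p\in(1,\infty)$ and let $E$ be a compact planar set of finite length.
We prove that $E$ is removable for Lipschitz $p$-harmonic functions if and
only if it is purely unrectifiable. For $p=2$ this is a theorem of David and
Mattila. For $p\neq2$ it settles, for such sets, the Lipschitz endpoint left
open by Kilpel\"ainen and Zhong. In every dimension $n\ge2$, we show that a
compact set with a rectifiable part of positive $(n-1)$-dimensional measure
is never removable, and that some sets of positive measure are removable.
The non-removability theorem rests on an area integral estimate for bounded
gradients. It holds for general quasilinear equations, including the
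minimal surface equation.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

The theory of removable sets goes back to Painlev\'e, who showed that a
compact set of zero length is removable for bounded analytic functions.
Vitushkin \cite{V59} found that the converse fails, and two conjectures on
the role of geometry shaped the subject. The Denjoy conjecture says that a
compact subset of a rectifiable curve is not removable if it has positive
length. It follows from Calder\'on's theorem \cite{C77} on the Cauchy
integral and a duality argument (see \cite{DO82}). The Vitushkin conjecture
says that a compact set of finite length is removable exactly when it is
purely unrectifiable. It was proved by Mattila, Melnikov, and Verdera
\cite{MMV96} for Ahlfors regular sets and by David \cite{D98} in general.
Tolsa \cite{T03} later characterized all removable compact sets.

There is a parallel theory for Lipschitz harmonic functions on $\rn$, in
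which the Hausdorff measure $\ch^{n-1}$ replaces length. Uy \cite{U90}
constructed a removable set of positive measure, and Mattila and Paramonov
\cite{MP95} studied the associated capacity. The analogue of the Vitushkin
conjecture is due to David and Mattila \cite{DM00} for $n=2$ and to Nazarov,
Tolsa, and Volberg \cite{NTV14} for all $n$. Their proofs write the gradient
as the Riesz transform of a measure and use singular integrals.

Now, let $p\in(1,\infty)$ and $\Delta_pu:=\dv(|\nabla u|^{p-2}\nabla u)$.
Extending a theorem of Carleson \cite{C63}, Kilpel\"ainen and Zhong
\cite{KZ02} proved that, if $\alpha\in(0,1)$ and $s:=n-p+\alpha(p-1)>0$,
then a closed set $E$ is removable for $\alpha$-H\"older continuous
$p$-harmonic functions if and only if $\ch^s(E)=0$. At the endpoint
$\alpha=1$, the condition $\ch^{n-1}(E)=0$ is still sufficient, but the
description of the removable sets was left open. \emph{This raises the
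question of whether the Denjoy and the Vitushkin conjectures hold for
Lipschitz $p$-harmonic functions when $p\neq2$.}

Our aim is to prove the first of these statements in every dimension and the
second in the plane. For every $p\in(1,\infty)$, we obtain the following.
\begin{itemize}
\item[(a)] A compact set $E\subset\rn$ that is not purely unrectifiable is
not removable (Theorem \ref{denjoy}).
\item[(b)] A compact set $E\subset\rr^2$ of finite length is removable if and
only if it is purely unrectifiable (Theorems \ref{structure} and \ref{vit}).
\item[(c)] For every $n\ge2$, there is a removable compact set $E\subset\rn$
with $0<\ch^{n-1}(E)<\infty$ (Theorem \ref{cantor}).
\end{itemize}
We know of no earlier proof of any of these statements for $p\ne2$. We do
not decide whether (b) extends to $n\geq3$, and we do not characterize
removable sets of arbitrary size.

The difficulty is that $\Delta_p$ has no representation formula, so singular
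integrals and duality are both unavailable. The gradient estimates of
nonlinear potential theory (see, for instance, \cite{KM13}) do not replace
them. They involve the potential $\int|x-y|^{1-n}\,d\mu(y)$, which is
unbounded for every nonzero positive measure $\mu$ on a set of finite
$\ch^{n-1}$ measure.

For (a), we use instead the idea behind the good-$\lambda$ inequality of Lin,
Yang, Yang, and Yuan \cite[Lemma 3.6]{LYYY22}, which goes back to Fefferman
and Stein \cite{FS72}. In a region where a solution of a divergence form
equation is bounded, one bounds its area integral by testing the equation
against the solution times a weighted cutoff. This needs no kernel, and we
show that it works for gradients of solutions of nonlinear equations. To
supply the bound, we solve an equation whose source is switched off wherever
the gradient reaches a fixed threshold. The non-tangential maximal function
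of the gradient is then bounded everywhere, so the level sets and weights of
\cite{LYYY22} are not needed. The area integral estimate shows that the
source stays switched on along most of a rectifiable set.

The removability statements use a different method, namely the blow-up
scheme of De Lellis and Otto \cite{DO03} for the eikonal equation. After
blowing up at a typical singular point, the defects of all conservation laws
become constant multiples of one measure. In the plane, $\Delta_p$ has
infinitely many conservation laws. We combine those of high frequency into
quasiregular mappings of uniformly bounded distortion, and deduce from
Reimann's theorem that the limiting gradient takes only two values.

The article has four further sections.

Section \ref{pre} collects facts on quasilinear equations, Hausdorff
measures, and quasiregular mappings.

Section \ref{non} contains the area integral estimate (Lemma \ref{area}) and
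the proof of (a) for general quasilinear equations.

Section \ref{rem} shows that, in the plane, the measure $\Delta_pu$ is carried
by a rectifiable set (Subsection \ref{s1}), and constructs the example in (c)
(Subsection \ref{s2}).

Section \ref{appl} draws the consequences for $p$-harmonic functions and
minimal graphs.

We end with notation. Let $\nn:=\{1,2,\ldots\}$. We write $f\ls g$ when
$f\le Cg$ for a constant $C$ whose dependence is stated in the context, and
$f\sim g$ when $f\ls g\ls f$. The open ball with center $x$ and radius $r$ is
$B(x,r)$. For a set $A$, $\mathbf 1_A$ is its indicator, $|A|$ its Lebesgue
measure, and $\mu|_A$ the restriction of $\mu$ to $A$. Measures converge when
their integrals against every continuous function of compact support do.
Throughout, $n\geq2$ and $s_+:=\max\{s,0\}$.

\section{Preliminaries}\label{pre}

This section fixes the definitions and records the standard tools used below.

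\subsection{Quasilinear Equations and Removable Sets}

\begin{definition}
Let $\ba:\rn\to\rn$ be continuous. A locally Lipschitz real function $u$ on an
open set $U$ is \emph{$\ba$-harmonic} if $\dv\ba(\nabla u)=0$ in the sense of
distributions. It is \emph{$p$-harmonic} if this holds with
$\ba(\xi):=|\xi|^{p-2}\xi$. A compact set $E$ is \emph{removable for Lipschitz
$\ba$-harmonic functions} if, for every open $U\supset E$, every Lipschitz
function on $U$ that is $\ba$-harmonic in $U\setminus E$ is $\ba$-harmonic
in $U$.
\end{definition}

For non-removability, ellipticity at a single point is enough.

\begin{assumption}\label{ell}
The field $\ba:\rn\to\rn$ is continuous, it is $C^1$ near a point $\xi_0$, and
$D\ba(\xi_0)\eta\cdot\eta>0$ for every $\eta\neq0$.
\end{assumption}

The field $|\xi|^{p-2}\xi$ satisfies Assumption \ref{ell} at every
$\xi_0\ne0$. The next lemma is an easy case of a theorem of Boccardo and
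Murat \cite{BM92}.

\begin{lemma}\label{compact}
Let $\ba$ be continuous, with $[\ba(\xi)-\ba(\eta)]\cdot(\xi-\eta)>0$ whenever
$\xi\ne\eta$. Let $\{u_j\}$ be uniformly Lipschitz on a ball $B$ and converge
uniformly to $u$. If $\mu_j:=\dv\ba(\nabla u_j)$ are measures with
$\sup_j|\mu_j|(B)<\infty$, then $\nabla u_j\to\nabla u$ in measure on $B$.
\end{lemma}

\begin{proof}
Let $0\le\psi\in C_{\rm c}^\infty(B)$. Testing with $\psi(u_j-u)$ gives
\begin{align*}
&\int\psi[\ba(\nabla u_j)-\ba(\nabla u)]\cdot\nabla(u_j-u)
=-\int\psi(u_j-u)\,d\mu_j\\
&\qquad-\int(u_j-u)\ba(\nabla u_j)\cdot\nabla\psi
-\int\psi\,\ba(\nabla u)\cdot\nabla(u_j-u).
\end{align*}
The first two terms on the right tend to $0$ by uniform convergence, and the
third by weak-$*$ convergence of the gradients. For each $s>0$, the quantity
$[\ba(\xi)-\ba(\eta)]\cdot(\xi-\eta)$ has a positive lower bound when
$\xi,\eta$ stay bounded and $|\xi-\eta|\ge s$. The conclusion follows.
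\end{proof}

\subsection{Sets of Finite Hausdorff Measure}

A Borel set $E\subset\rn$ is \emph{rectifiable} if countably many $C^1$
hypersurfaces cover $\ch^{n-1}$-almost all of it. It is \emph{purely
unrectifiable} if it meets each $C^1$ hypersurface in an $\ch^{n-1}$-null set.
Lipschitz graphs lead to the same notions. For a measure $\sigma$, a point
$x$, and $r>0$, let
$$\sigma_{x,r}(A):=r^{1-n}\sigma(x+rA).$$
The following facts are consequences of \cite[Theorems 6.2 and 15.6, and
Corollary 15.20]{M95}.

\begin{lemma}\label{gmt}
Let $E\subset\rn$ be a Borel set with $\ch^{n-1}(E)<\infty$, and let
$\sigma:=\ch^{n-1}|_E$.
\begin{itemize}
\item[\rm(i)] For $\sigma$-almost every $x$,
$0<\limsup_{r\to0}r^{1-n}\sigma(B(x,r))<\infty$.
\item[\rm(ii)] A Borel set $J\subset E$ is rectifiable if, for $\sigma$-almost
every $x\in J$, $\sigma_{x,r}$ converges as $r\to0$ to a measure carried by a
hyperplane through the origin.
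\end{itemize}
\end{lemma}

We also need Painlev\'e's covering argument in the following form.

\begin{lemma}\label{painleve}
Let $E$ be relatively closed in an open set $U\subset\rn$, with
$\ch^{n-1}(E)<\infty$. If $F\in L^\infty(U;\cc^n)$ and $\dv F=0$ in
$U\setminus E$, then $\dv F=g\,\ch^{n-1}|_E$ in $U$ for a bounded Borel
function $g$.
\end{lemma}

\begin{proof}
Let $V\subset U$ be open, $\psi\in C_{\rm c}^\infty(V)$, and $\delta>0$. Cover
$E\cap\supp\psi$ by finitely many balls $B(x_j,r_j)$ with $r_j<\delta$ and
$\sum_jr_j^{n-1}\ls\ch^{n-1}(E\cap V)+\delta$. Let
$$\eta(x):=\max_j\min\{1,(2-|x-x_j|/r_j)_+\}.$$
Then $\|\nabla\eta\|_{L^1}\ls\sum_jr_j^{n-1}$ and
$\|\eta\|_{L^1}\ls\delta\sum_jr_j^{n-1}$. Since $(1-\eta)\psi$ has compact
support in $U\setminus E$, we have
$\int F\cdot\nabla\psi=\int F\cdot\nabla(\eta\psi)$. Letting $\delta\to0$, we
obtain
$$\Big|\int F\cdot\nabla\psi\Big|\ls
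\|F\|_{L^\infty}\|\psi\|_{L^\infty}\ch^{n-1}(E\cap V).$$
Thus, $\dv F$ is a measure with $|\dv F|\ls\|F\|_{L^\infty}\ch^{n-1}|_E$, and
the Radon--Nikodym theorem applies.
\end{proof}

\subsection{Quasiregular Mappings}

A map $X\in W^{1,2}_{\rm loc}(\rr^2;\rr^2)$ is \emph{$K$-quasiregular} if
$|DX|^2\le K\det DX$ almost everywhere, where $|DX|$ is the operator norm.
The Sto\"ilow factorization gives $X=P\circ\phi$, where $P$ is entire and
$\phi$ is a $K$-quasiconformal homeomorphism of the plane. Moreover,
$|\phi^{-1}(y)|=O(|y|^K)$ as $y\to\infty$ (see \cite[Chapters 3 and 5]{AIM09}).
Reimann \cite{R74} proved that $\|\log\det D\phi\|_{\rm BMO}\le C$ and
$\|f\circ\phi\|_{\rm BMO}\le C\|f\|_{\rm BMO}$, with $C$ depending only on $K$.

\begin{lemma}\label{bmo}
If $X$ is $K$-quasiregular, Lipschitz on $\rr^2$, and not constant, then
$DX\ne0$ almost everywhere and $\|\log|DX|\|_{{\rm BMO}(\rr^2)}\le C$, where
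$C$ depends only on $K$.
\end{lemma}

\begin{proof}
The entire function $P=X\circ\phi^{-1}$ is $O(|y|^K)$, so it is a non-constant
polynomial of degree at most $K$. Hence $\log|P'|$ is a constant plus at most
$K$ translates of $\log|y|$. Now, apply Reimann's estimates to
$$\log\det DX=2\log|P'\circ\phi|+\log\det D\phi,$$
and note that $|DX|^2\sim\det DX$.
\end{proof}

\section{Non-removability of Rectifiable Sets}\label{non}

This section proves the nonlinear version of the Denjoy conjecture.

\begin{theorem}\label{denjoy}
Let $\ba$ satisfy Assumption \ref{ell}, and let $E\subset\rn$ be compact and
not purely unrectifiable. For every $\gamma>0$, there exist a Lipschitz
function $u$ on $\rn$ and a nonzero finite positive measure $\mu$ supported
in $E$ such that
$$-\dv\ba(\nabla u)=\mu\ \ \text{in}\ \rn\quad\text{and}\quad
\|\nabla u-\xi_0\|_{L^\infty(\rn)}\le\gamma.$$
In particular, $E$ is not removable for Lipschitz $\ba$-harmonic functions.
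\end{theorem}

\begin{remark}
For the Laplacian, the non-removability is a known consequence of the
boundedness of Riesz transforms on Lipschitz graphs (see \cite{MP95}).
\end{remark}

We first treat a normalized problem. Write points of $\rn$ as
$z=(x,t)\in\rr^{n-1}\times\rr$, and let $B'_r$ be the closed ball of radius
$r$ about the origin of $\rr^{n-1}$. Assume that
\begin{equation}\label{norm}
\begin{cases}
\bb\in C^1(\rn;\rn),\quad \bb(0)=0,\quad |D\bb|\le\ez,\\
\varphi\in C^1(\rr^{n-1}),\quad \supp\varphi\subset B_2',\quad
|\nabla\varphi|\le\ez,\\
S\subset B_1'\ \text{is compact},\quad |S|\ge|B_1'|/2.
\end{cases}
\end{equation}
Here $\ez>0$ is small in terms of $n$. For $\delta\in(0,1/100)$, let
$$m_\delta(x,t):=\frac1{2\delta}\mathbf 1_S(x)
\mathbf 1_{(-\delta,\delta)}(t-\varphi(x)),$$
so that $\int m_\delta=|S|$. All implicit constants in this section depend
only on $n$. In particular, they do not depend on $\ez$ or $\delta$.

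\begin{lemma}\label{approx}
Let $q:=2n$. There exists $w\in C^1(\rn)\cap W^{2,q}_{\rm loc}(\rn)$ such that
$|\nabla w|\le1$, $\|\nabla w\|_{L^q(\rn)}\ls\ez$, and
\begin{equation}\label{eqw}
-\Delta w-\dv\bb(\nabla w)=\ez(1-|\nabla w|)m_\delta\quad\text{in}\ \rn.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\mathcal R:=\nabla(-\Delta)^{-1}\dv$ is bounded on $L^q(\rn)$
and on $W^{1,q}(\rn)$. The operator $\mathcal I:=\nabla(-\Delta)^{-1}$, whose
kernel is $O(|z|^{1-n})$, is bounded from $L^q(B(0,3))$ to $W^{1,q}(\rn)$.
Let
$$\mathcal C:=\{g\in L^q(\rn):\ 0\le g\le\ez m_\delta\}.$$
For $g\in\mathcal C$ and small $\ez$, the map
$F\mapsto\mathcal R\bb(F)+\mathcal Ig$ is a $\frac12$-contraction of
$L^q(\rn;\rn)$. Its fixed point $F_g$ depends continuously on $g$ in $L^q$.
Iterating from $0$, we see that $\|F_g\|\le2\|\mathcal Ig\|$ in the norms of
both $L^q$ and $W^{1,q}$. Since $q>n$, the map
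$g\mapsto\ez(1-|F_g|)_+m_\delta$ is a continuous self-map of $\mathcal C$ with
precompact image. By Schauder's theorem it has a fixed point $g$. The field
$F:=F_g$ is curl free, continuous, and tends to $0$ at infinity. Write
$F=\nabla w$. Then $-\dv(F+\bb(F))=g$.

On the open set $O:=\{|F|>1\}$, we have $g=0$. Differentiating in a unit
direction $e$, we find that
$$\dv([I+D\bb(F)]\nabla\p_ew)=0\quad\text{in}\ O.$$
For $c>1$, the function $(\p_ew-c)_+$ has compact support in $O$. Using it as
a test function shows that it vanishes. Hence $|F|\le1$, and \eqref{eqw}
follows.

Finally, the function $\int_S|z-(y,\varphi(y))|^{1-n}\,dy$ is
$O(\log(2+|t-\varphi(x)|^{-1}))$ everywhere and $O(|z|^{1-n})$ for $|z|\ge3$.
Its $L^q$ norm is therefore $\ls1$. Averaging over vertical translations
gives $\|\mathcal Ig\|_{L^q}\ls\ez$, and so $\|F\|_{L^q}\ls\ez$.
\end{proof}

The point is now to keep the right-hand side of \eqref{eqw} from
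disappearing as $\delta\to0$. We flatten the graph by the change of variables
of Dahlberg, Kenig, and Stein (see \cite{D86,KP01}). Fix a smooth probability
density $\varrho$ supported in $B_1'$, and let
$$\Psi(x,t):=\Big(x,\ t+\int\varphi(x-ty)\varrho(y)\,dy\Big).$$
Then $|D\Psi-I|\ls\ez$, so $\Psi$ is a $C^1$ diffeomorphism of $\rn$. It is
smooth for $t\ne0$. The Fourier transform of $D^2\Psi$ in $x$ is
$O(|\xi|^2(1+|t\xi|)^{-2}|\widehat\varphi(\xi)|)$. Thus, by Plancherel's
theorem,
\begin{equation}\label{psi}
\int_\rn|t||D^2\Psi|^2\,dz\ls\|\nabla\varphi\|_{L^2}^2\ls\ez^2.
\end{equation}
Let $w$ be as in Lemma \ref{approx}, and let $g$ be the right-hand side of
\eqref{eqw}. Put $W:=w\circ\Psi$, $J:=\det D\Psi$,
$\widetilde F:=(\nabla w)\circ\Psi=(D\Psi)^{-T}\nabla W$, and
$$H:=[J(D\Psi)^{-1}-(D\Psi)^T]\widetilde F+J(D\Psi)^{-1}\bb(\widetilde F).$$
Changing variables in the weak form of \eqref{eqw}, we obtain
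\begin{equation}\label{eqW}
-\Delta W=\widetilde g+\dv H,\qquad
0\le\widetilde g:=J\,(g\circ\Psi)\ls\frac\ez\delta
\mathbf 1_{B_1'\times(-2\delta,2\delta)}.
\end{equation}
Since $|\widetilde F|\le1$, we have
\begin{equation}\label{H}
|\nabla W|\le2,\quad |H|\ls\ez,\quad\text{and}\quad
|\nabla H|\ls\ez|\nabla^2W|+|D^2\Psi|\ \ \text{for}\ t\ne0.
\end{equation}
Fix $\chi\in C_{\rm c}^\infty(B(0,4))$ with $0\le\chi\le1$ and $\chi=1$ on
$B(0,3)$. The following area integral estimate is the main step.

\begin{lemma}\label{area}
If $\ez$ is small enough, then
$$\int_\rn(|t|-2\delta)_+\chi^2|\nabla^2W|^2\,dz\ls1\quad\text{and}\quad
\int_\rn(|t|-2\delta)_+\chi^2|\nabla H|^2\,dz\ls\ez^2.$$
\end{lemma}

\begin{proof}
We work in the region $t>2\delta$, since the region $t<-2\delta$ is
symmetric. Let
$$Z:=(\nabla_xW,\ \p_tW+H_n).$$
By \eqref{eqW}, $\Delta W=-\dv H$ in this region. Therefore,
$$\Delta Z_j=-\p_j\dv H\ \ \text{for}\ j<n,\quad\text{and}\quad
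\Delta Z_n=\sum_{j<n}\p_j(\p_jH_n-\p_tH_j).$$
That is, $\Delta Z=\sum_{j<n}\p_jY_j$ with $|Y_j|\ls|\nabla H|$, and only
horizontal derivatives fall on the $Y_j$. By \eqref{H}, $|Z|\ls1$. Since
$|\nabla^2W|\le|\nabla Z|+|\nabla H|$, \eqref{H} also gives, for small $\ez$,
$$|\nabla H|\ls\ez|\nabla Z|+|D^2\Psi|.$$
Let $\vartheta:=(t-2\delta)\chi^2$ and
$\mathcal A^2:=\int_{t>2\delta}\vartheta|\nabla Z|^2$. This is finite because
$w\in W^{2,q}_{\rm loc}$. By \eqref{psi},
\begin{equation}\label{HA}
\int_{t>2\delta}\vartheta|\nabla H|^2\ls\ez^2(\mathcal A+1)^2.
\end{equation}
Testing the equation for $Z$ with $\vartheta Z$ yields
$$\mathcal A^2=\frac12\int_{t=2\delta}\chi^2|Z|^2\,dx
+\frac12\int_{t>2\delta}|Z|^2\Delta\vartheta
+\sum_{j<n}\int_{t>2\delta}Y_j\cdot(\vartheta\,\p_jZ+Z\,\p_j\vartheta).$$
The first two terms are $\ls1$ because $Z$ is bounded. For $j<n$, we have
$|\p_j\vartheta|\ls\vartheta^{1/2}\mathbf 1_{B(0,4)}$. Hence the last term is
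$\ls\ez(\mathcal A+1)^2$, by \eqref{HA} and the Cauchy--Schwarz inequality.
For small $\ez$, it follows that $\mathcal A\ls1$. Together with \eqref{HA},
this gives both estimates.
\end{proof}

The next lemma converts the area integral into a bound on the thin layer.

\begin{lemma}\label{trace}
Let $V\in W^{1,2}(\rn)$, $h\in L^2(\rn)$, and $G\in L^2(\rn;\rn)$ have compact
support. Assume that $G\in W^{1,2}(\{|t|>2\delta\})$ and
$-\Delta V=h+\dv G$. Then
$$\frac1\delta\int_{|t|<2\delta}|\nabla V|^2\ls
\Big[\int_\rr\|h(\cdot,t)\|_{L^2}\,dt\Big]^2
+\frac1\delta\int_{|t|<2\delta}|G|^2
+\int_\rn(|t|-2\delta)_+|\nabla G|^2.$$
\end{lemma}

\begin{proof}
Take the Fourier transform in $x$. For $\xi\ne0$, the operator
$|\xi|^2-\p_t^2$ has the fundamental solution $e^{-|\xi||t|}/(2|\xi|)$. Thus,
$$|\widehat{\nabla V}(\xi,t)|\ls\int_\rr|\widehat h(\xi,s)|\,ds
+|\widehat G(\xi,t)|
+\sum_\pm\Big|\int_{\pm(s-t)>0}|\xi|e^{-|\xi||s-t|}\widehat G(\xi,s)\,ds\Big|.$$
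Let $|t|<2\delta$. The first two terms are controlled by Plancherel's theorem
and Minkowski's inequality. The part of the last integrals with
$|s|<2\delta$ is controlled by Young's inequality in $t$, since
$\int_\rr|\xi|e^{-|\xi||t|}\,dt=2$.

For the part with $s>2\delta$, put $\Gamma(r):=\widehat G(\xi,2\delta+r)$.
This part is at most
\begin{align*}
\Big|\int_0^\infty|\xi|e^{-|\xi|r}\Gamma\,dr\Big|
&=\Big|\int_0^\infty r|\xi|e^{-|\xi|r}(|\xi|\Gamma-\Gamma')\,dr\Big|\\
&\le\frac12\Big[\int_0^\infty r\,\big||\xi|\Gamma-\Gamma'\big|^2\,dr\Big]^{1/2}.
\end{align*}
Its square has integral in $\xi$ bounded by a multiple of
$\int(t-2\delta)_+|\nabla G|^2$. The part with $s<-2\delta$ is treated in the
same way.
\end{proof}

We can now combine Lemmas \ref{approx}, \ref{area}, and \ref{trace}.

\begin{proof}[Proof of Theorem \ref{denjoy}]
There are three steps.

{\bf Step 1}. Under \eqref{norm}, we bound $\int g$ from below. Add a constant
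to $w$ so that $W(0)=0$. Since $\|\nabla W\|_{L^q}\ls\ez$, Morrey's inequality
gives $|W|\ls\ez$ on $B(0,4)$. By \eqref{eqW}, Lemma \ref{trace} applies to
$$V:=\chi W,\quad G:=\chi H,\quad
h:=\chi\widetilde g-(H+2\nabla W)\cdot\nabla\chi-W\Delta\chi.$$
All three terms on its right-hand side are $\ls\ez^2$, by \eqref{eqW},
\eqref{H}, and Lemma \ref{area}. Consequently,
$$\int_\rn|\nabla w|^2m_\delta\ls
\frac1\delta\int_{B_1'\times(-2\delta,2\delta)}|\nabla W|^2\ls\ez^2.$$
Since $|S|\sim1$, we can fix $\ez$, depending only on $n$, so that
\begin{equation}\label{mass}
\ez|S|\ge\int_\rn g=\ez\Big(|S|-\int_\rn|\nabla w|m_\delta\Big)
\ge\frac{\ez|S|}2
\end{equation}
for every $\delta\in(0,1/100)$.

{\bf Step 2}. Let $\delta\to0$. Along a subsequence, the functions $w$
converge locally uniformly to a function $w_0$ with $|\nabla w_0|\le1$, and
the measures $g\,dz$ converge to a positive measure $\mu_0$ supported in
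$\{(x,\varphi(x)):x\in S\}$. By \eqref{mass}, $\mu_0\neq0$. Lemma
\ref{compact}, applied to the field $\eta+\bb(\eta)$, shows that the gradients
converge locally in measure. Hence
\begin{equation}\label{w0}
-\Delta w_0-\dv\bb(\nabla w_0)=\mu_0\quad\text{in}\ \rn.
\end{equation}

{\bf Step 3}. We reduce the theorem to \eqref{norm}. Let $M:=D\ba(\xi_0)$ and
$P:=[(M+M^T)/2]^{-1/2}$. For $s>0$, let
$$\bb_s(\eta):=s^{-1}P[\ba(\xi_0+sP\eta)-\ba(\xi_0)]-PMP\eta.$$
As $s\to0$, $\bb_s\to0$ in $C^1(B(0,2))$. Fix $s$ small and multiply $\bb_s$
by a cutoff. This gives $\bb$ as in \eqref{norm} with $\bb=\bb_s$ on the
closed unit ball.

The set $P(E)$ meets some $C^1$ hypersurface in a set of positive measure.
Choose a density point of this intersection, move it to the origin, make the
tangent plane horizontal, and magnify. After enough magnification, the image
of $P(E)$ contains $\{(x,\varphi(x)):x\in S\}$ for some $\varphi$ and $S$ as in
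\eqref{norm}. The conditions on $\bb$ are invariant under rotations, and the
form of \eqref{w0} is preserved by $w_0\mapsto r^{-1}w_0(z_0+r\,\cdot)$. So
Step 2 gives a solution of \eqref{w0} with $|\nabla w_0|\le1$ and with
$\mu_0\ne0$ supported in $P(E)$.

Let $u(z):=\xi_0\cdot z+sw_0(Pz)$. Since $PMP-I$ is antisymmetric,
$$\dv\ba(\nabla u)=s[\Delta w_0+\dv\bb(\nabla w_0)]\circ P.$$
Thus, $-\dv\ba(\nabla u)$ is a nonzero finite positive measure supported in
$E$. Also, $|\nabla u-\xi_0|\le s|P|\le\gamma$ if $s$ was chosen small enough.
\end{proof}

\section{Removability of Purely Unrectifiable Sets}\label{rem}

This section contains two results in the opposite direction.

\begin{theorem}\label{structure}
Let $p\in(1,\infty)$, and let $E$ be relatively closed in an open set
$U\subset\rr^2$, with $\ch^1(E)<\infty$. Let $u$ be Lipschitz on $U$ and
$p$-harmonic in $U\setminus E$. Then $\Delta_pu=g\,\ch^1|_E$, where $g$ is
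bounded and the set $\{x\in E:\ g(x)\ne0\}$ is rectifiable. In particular, if
$E$ is purely unrectifiable, then $u$ is $p$-harmonic in $U$.
\end{theorem}

\begin{remark}
For $p=2$, the last assertion is due to David and Mattila \cite{DM00}. In
that case, the idea of our proof is easy to state. Let $f:=\p_1u-i\p_2u$.
After blowing up at a typical point with $g\neq0$, the measures $\bar\p f$,
$\bar\p(f^2)$, and $\bar\p(f^3)$ become fixed multiples of one positive
measure. Then $f^2-cf$ is bounded and entire for some constant $c$, so $f$
takes at most two values. If it takes two, the three multipliers determine
them.
\end{remark}

\begin{theorem}\label{cantor}
For every $n\ge2$, there exists a compact set $E\subset\rn$ with
$0<\ch^{n-1}(E)<\infty$ that is removable for Lipschitz $p$-harmonic functions
for every $p\in(1,\infty)$.
\end{theorem}

\begin{remark}
For $p=2$, such sets were constructed in \cite{U90}; see also \cite{MP95}.
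\end{remark}

Both proofs start from the same blow-up. We call a continuous map
$\Phi:\rn\to\cc^n$ a \emph{conservation law} if $\dv\Phi(\nabla h)=0$ for
every $p$-harmonic function $h$ on every open set.

\begin{lemma}\label{blow}
Let $E$ be relatively closed in an open set $U\subset\rn$, and let
$\sigma:=\ch^{n-1}|_E$ be finite. Let $u$ be Lipschitz on $U$ and $p$-harmonic
in $U\setminus E$. Let $\{\Phi_k\}_{k\geq0}$ be an at most countable family of
conservation laws with $\Phi_0(\xi)=|\xi|^{p-2}\xi$. Then
$\dv\Phi_k(\nabla u)=g_k\sigma$ with each $g_k$ bounded.

Moreover, the following holds for $\sigma$-almost every $x$. Each sequence
$r_j\to0$ has a subsequence along which $\sigma_{x,r_j}$ converges to a Radon
measure $\nu$, and there is a Lipschitz function $v$ on $\rn$ with
$$\dv\Phi_k(\nabla v)=g_k(x)\,\nu\quad\text{for every}\ k.$$
\end{lemma}

\begin{proof}
The first assertion is Lemma \ref{painleve}. By Lemma \ref{gmt}(i) and the
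Lebesgue--Besicovitch differentiation theorem, $\sigma$-almost every $x$
satisfies, for every $k$ and as $r\to0$,
\begin{equation}\label{leb}
\sigma(B(x,r))=O(r^{n-1})\quad\text{and}\quad
\int_{B(x,r)}|g_k-g_k(x)|\,d\sigma=o(r^{n-1}).
\end{equation}
The functions $u_j(y):=[u(x+r_jy)-u(x)]/r_j$ are uniformly Lipschitz, and
$$\dv\Phi_k(\nabla u_j)=g_k(x+r_j\,\cdot)\,\sigma_{x,r_j}.$$
Along a subsequence, $\sigma_{x,r_j}\to\nu$ and $u_j\to v$ locally uniformly.
By \eqref{leb}, the right-hand sides tend to $g_k(x)\nu$. By the equation for
$k=0$ and Lemma \ref{compact}, $\nabla u_j\to\nabla v$ locally in measure.
Hence the left-hand sides tend to $\dv\Phi_k(\nabla v)$.
\end{proof}

\subsection{Proof of Theorem \ref{structure}}\label{s1}

We identify $\rr^2$ with $\cc$ and use $1$-forms in place of vector fields.
For $\omega=P\,dx_1+Q\,dx_2$, we identify $d\omega$ with $\p_1Q-\p_2P$, which
is the divergence of $(Q,-P)$. For $\xi=\rho e^{i\theta}\ne0$, let
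$$e^1(\xi):=\cos\theta\,dx_1+\sin\theta\,dx_2\quad\text{and}\quad
e^2(\xi):=-\sin\theta\,dx_1+\cos\theta\,dx_2.$$
For $k\in\nn$, let
$$\kappa_k:=\frac{p-2}{2k}+\sqrt{p-1+\frac{(p-2)^2}{4k^2}}>0\quad\text{and}
\quad\lambda_k:=1+k\kappa_k,$$
and put $\kappa_\infty:=\sqrt{p-1}$. The sequence $\{\lambda_k\}$ is strictly
increasing and, as $k\to\infty$,
\begin{equation}\label{asym}
\kappa_k\to\kappa_\infty,\qquad
\lambda_{k+1}-\lambda_k\to\kappa_\infty,\qquad
\kappa_k/\kappa_{k+1}=1+O(k^{-2}).
\end{equation}
Define $\Theta_k:=e^1+i\kappa_ke^2$ for $k\in\nn\cup\{\infty\}$, and
$$\omega_0(\xi):=\rho^{p-1}e^2(\xi),\qquad
\omega_k(\xi):=\rho^{\lambda_k}e^{-ik\theta}\Theta_k(\xi)\ \ \text{for}\
k\in\nn.$$
With $\omega_k(0):=0$, these forms are continuous in $\xi$, and
$d\omega_0(\nabla u)=\Delta_pu$. They come from separating variables in the
hodograph plane, a classical device for this equation (see, for instance,
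\cite{IM89}).

\begin{lemma}\label{laws}
If $h$ is $p$-harmonic in a planar domain, then $d\omega_k(\nabla h)=0$ for
every $k\in\nn$.
\end{lemma}

\begin{proof}
We may assume that $h$ is not constant. Then $h$ is $C^1$, its critical points
are isolated, and it is smooth away from them (see \cite{M88}). A locally
bounded closed form remains closed across a point, by Lemma \ref{painleve}.
So it suffices to work where $\nabla h=\rho e^{i\theta}\ne0$.

There, $de^1=d\theta\wedge e^2$ and $de^2=-d\theta\wedge e^1$. Let
$s:=\log\rho$. Since $\rho e^1=dh$ and $\rho^{p-1}e^2$ are closed,
$$ds\wedge e^1=-d\theta\wedge e^2\quad\text{and}\quad
(p-1)\,ds\wedge e^2=d\theta\wedge e^1.$$
It follows that
$$\rho^{-\lambda_k}e^{ik\theta}d\omega_k(\nabla h)
=(1+k\kappa_k-\lambda_k)\,d\theta\wedge e^2
+i\Big(\frac{\kappa_k\lambda_k}{p-1}-k-\kappa_k\Big)d\theta\wedge e^1.$$
The first coefficient vanishes by definition. The second vanishes because
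$k\kappa_k^2-(p-2)\kappa_k-(p-1)k=0$.
\end{proof}

The heart of the proof is the following classification of the blow-up limits.

\begin{proposition}\label{rigid}
Let $\{\ell_k\}_{k\ge0}\subset\cc$ with $\ell_0\ne0$. Let $v$ be Lipschitz on
$\rr^2$, and let $\nu$ be a nonzero positive Radon measure such that
\begin{equation}\label{split}
d\omega_k(\nabla v)=\ell_k\nu\quad\text{for every}\ k\ge0.
\end{equation}
Then $\nu=c\,\ch^1|_\Sigma$ for a line $\Sigma$ and a constant $c>0$. Both $c$
and the direction of $\Sigma$ are determined by $p$ and $\{\ell_k\}_{k\ge0}$.
\end{proposition}

For $p=2$, a similar classification by means of a quadratic identity appears
in the work of Jaye and Nazarov \cite{JN14} on reflectionless measures. The
use of conservation laws of high frequency is in the spirit of DiPerna
\cite{D83}.

We first build quasiregular mappings from \eqref{split}. Let
$$\zeta_k(\rho e^{i\theta}):=\rho^{\lambda_{k+1}-\lambda_k}e^{-i\theta}
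\quad\text{and}\quad
\zeta_\infty(\rho e^{i\theta}):=\rho^{\kappa_\infty}e^{-i\theta}.$$
These are homeomorphisms of $\cc$, and $\zeta_k\to\zeta_\infty$ pointwise.

\begin{lemma}\label{pair}
Assume \eqref{split}. For every large $k$, there exist $a_k,b_k\in\cc$ with
$|a_k|+|b_k|=1$ and a Lipschitz $K$-quasiregular map $X_k$ on $\rr^2$ such
that
$$|DX_k|\sim|\nabla v|^{\lambda_k}|a_k-b_k\zeta_k(\nabla v)|
\quad\text{almost everywhere}.$$
Here $K$ and the implicit constants depend only on $p$.
\end{lemma}

\begin{proof}
If $\ell_k=0$, take a complex function $X_k$ with $dX_k=\omega_k(\nabla v)$,
and $(a_k,b_k):=(1,0)$. If $\ell_{k+1}=0$, take
$dX_k=\omega_{k+1}(\nabla v)$ and $(a_k,b_k):=(0,1)$. Assume from now on that
$\ell_k\ell_{k+1}\ne0$.

Let $\delta_k:=(\kappa_k/\kappa_{k+1}-1)/2$. By \eqref{asym}, we may assume
that $(2+4k)|\delta_k|\le1/2$. Define real-linear maps of $\cc$ by
$$L_\theta\alpha:=(1+\delta_k)\alpha-\delta_ke^{2ik\theta}\overline\alpha.$$
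Then $|L_\theta\alpha-\alpha|\le2|\delta_k||\alpha|$ and
$\Re(\beta L_\theta\alpha)=\Re(\alpha L_{-\theta}\beta)$. Since
$\Theta_k=(1+\delta_k)\Theta_{k+1}-\delta_k\overline{\Theta_{k+1}}$, we have,
for all $\alpha,\beta\in\cc$,
\begin{equation}\label{comb}
\Re(\alpha\omega_k-\beta\omega_{k+1})
=\Re\big(\rho^{\lambda_k}e^{-ik\theta}[L_\theta\alpha-\beta\zeta_k]
\Theta_{k+1}\big).
\end{equation}

The closed curve $\theta\mapsto L_{-\theta}(\ell_{k+1}e^{i\theta})$ winds once
around $0$, so it meets the ray through $\ell_k$. Choose $\theta_*$ and
$r_*>0$ with $L_{-\theta_*}(\ell_{k+1}e^{i\theta_*})=r_*\ell_k$. Put
$\zeta_*:=r_*e^{-i\theta_*}$ and
$\beta(\alpha):=\zeta_*^{-1}L_{\theta_*}\alpha$. Then
$\Re(\beta(\alpha)\ell_{k+1})=\Re(\alpha\ell_k)$. By \eqref{split}, the bounded
real form
$$\eta_\alpha:=\Re[\alpha\omega_k(\nabla v)-\beta(\alpha)\omega_{k+1}(\nabla v)]$$
is therefore closed on $\rr^2$, for every $\alpha\in\cc$. Let $X=(X^1,X^2)$ be
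a Lipschitz map with $dX^1=\eta_1$ and $dX^2=\eta_{-i}$.

Where $\nabla v=0$, we have $DX=0$. Where $\nabla v=\rho e^{i\theta}\ne0$, put
$y:=\zeta_k(\nabla v)/\zeta_*$. With $\beta=\beta(\alpha)$, the bracket in
\eqref{comb} equals
$$N\alpha:=(1-y)L_{\theta_*}\alpha+(L_\theta-L_{\theta_*})\alpha.$$
Since $y/|y|=e^{-i(\theta-\theta_*)}$, we have
$$|e^{2ik\theta}-e^{2ik\theta_*}|\le2k\big|1-y/|y|\big|\le4k|1-y|.$$
Therefore,
$$|N\alpha-(1-y)\alpha|\le(2+4k)|\delta_k||1-y||\alpha|
\le\tfrac12|1-y||\alpha|.$$
Thus, $\det N\ge0$ and both singular values of $N$ are comparable to $|1-y|$.

By \eqref{comb}, $(DX)^T$ is the composition of complex conjugation, $N$,
multiplication by $\rho^{\lambda_k}e^{-ik\theta}$, and the map
$$\gamma\mapsto\Re(\gamma\Theta_{k+1})
=(\Re\gamma)e^1-\kappa_{k+1}(\Im\gamma)e^2.$$
The first and the last of these maps reverse orientation, and their singular
values are comparable to $1$. Hence $X$ is $K$-quasiregular and
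$|DX|\sim\rho^{\lambda_k}|1-y|$. It remains to divide $X$ and the pair
$(1,\zeta_*^{-1})$ by $1+r_*^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rigid}]
Since $\ell_0\nu\ne0$, the gradient $\nabla v$ is not constant. Steps 1 and 2
show that it takes exactly two values, up to a null set. Steps 3 and 4
identify $\nu$.

{\bf Step 1}. If some $X_k$ is constant, then $\nabla v$ is almost everywhere
either $0$ or the zero of $a_k-b_k\zeta_k$, and we pass to Step 3. Otherwise,
Lemmas \ref{bmo} and \ref{pair} show that $\nabla v\ne0$ almost everywhere and
that the functions
$$G_k:=\log|\nabla v|+\lambda_k^{-1}\log|a_k-b_k\zeta_k(\nabla v)|$$
satisfy $\|G_k\|_{\rm BMO}\ls\lambda_k^{-1}$. Along a subsequence,
$G_k(x)-G_k(x')\to0$ for almost every pair $(x,x')$, and
$(a_k,b_k)\to(a,b)\ne(0,0)$.

The function $a-b\zeta_\infty$ has at most one zero $\xi^*$. Let
$A:=\{\nabla v=\xi^*\}$, with $A:=\emptyset$ if there is no zero. The
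complement of $A$ has positive measure. Off $A$, we have
$G_k\to\log|\nabla v|$. Hence $|\nabla v|$ equals a constant $\rho_0>0$ almost
everywhere off $A$. On $A$, we have $\limsup_kG_k\le\log|\xi^*|$. So
$|\xi^*|\ge\rho_0$ if $|A|>0$.

{\bf Step 2}. Let $f:=e^{-i\theta}$, where $\nabla v=\rho e^{i\theta}$, and let
$z:=x_1+ix_2$. Then $e^1+ie^2=f\,dz$. By Step 1, there are two cases.

Suppose first that $|\nabla v|=\rho_0$ almost everywhere. Then
$$f\,dz=\rho_0^{-1}dv+i\rho_0^{1-p}\omega_0(\nabla v).$$
Since $\kappa_1=p-1$ and $\lambda_1=p$, we also have
$$\omega_1(\nabla v)=\rho_0^p\Big(\frac p2f^2\,dz+\frac{2-p}2\,d\overline z\Big).$$
By \eqref{split} and $\ell_0\ne0$, the form $(f^2-c_0f)\,dz$ is closed for some
$c_0\in\cc$. By Weyl's lemma and Liouville's theorem, $f^2-c_0f$ is constant.
So $\nabla v$ takes two values.

Suppose next that $|A|>0$ and $|\xi^*|>\rho_0$. Then
$$|\xi^*|^{-\lambda_k}e^{ik\arg\xi^*}\omega_k(\nabla v)\to
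\mathbf 1_A\Theta_\infty(\xi^*)\quad\text{in}\ L^\infty(\rr^2).$$
By \eqref{split}, the differential of the limit is a complex multiple of
$\nu$. Taking real and imaginary parts, we obtain $\nabla\mathbf 1_A=e\,\nu$
for a constant vector $e$, which is nonzero because $\mathbf 1_A$ is not
constant. Thus, $\mathbf 1_A$ is a monotone function of $e\cdot x$. So $A$ is
a half-plane and $\nu$ is carried by $\p A$. In the complementary open
half-plane, $|\nabla v|=\rho_0$ and $f\,dz$ is closed. There $f$ is holomorphic
and unimodular, hence constant. Again, $\nabla v$ takes two values.

{\bf Step 3}. Write $\nabla v=\xi^-+(\xi^+-\xi^-)\mathbf 1_D$ with
$\xi^+\ne\xi^-$. Since $\nabla v$ is curl free, $\mathbf 1_D$ is a function of
$(\xi^+-\xi^-)\cdot x$. Moreover,
$$\ell_0\nu=[\Phi_0(\xi^+)-\Phi_0(\xi^-)]\cdot\nabla\mathbf 1_D
\quad\text{and}\quad[\Phi_0(\xi^+)-\Phi_0(\xi^-)]\cdot(\xi^+-\xi^-)>0,$$
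where $\Phi_0(\xi)=|\xi|^{p-2}\xi$. As $\nu$ is positive, this function is
monotone. Hence $D$ is a half-plane, and $\nu=c\,\ch^1|_\Sigma$ with
$\Sigma:=\p D$ and $c>0$.

{\bf Step 4}. For a suitably oriented unit tangent $\tau$ of $\Sigma$,
\eqref{split} now reads
$$\ell_k=[\omega_k(\xi^+)-\omega_k(\xi^-)](\tau/c).$$
Let $R:=\max\{|\xi^+|,|\xi^-|\}$. Then, as $k\to\infty$,
$$R^{-\lambda_k}\ell_k=\sum_{\pm:\ |\xi^\pm|=R}\pm e^{-ik\arg\xi^\pm}
\Theta_\infty(\xi^\pm)(\tau/c)+o(1).$$
Each $\Theta_\infty(\xi)$ is an injective real-linear map from $\rr^2$ to
$\cc$. So the sum has one or two terms, with distinct frequencies and nonzero
coefficients. It follows that
$$\lim_{m\to\infty}\frac1m\sum_{k=1}^me^{ik\theta}R^{-\lambda_k}\ell_k
=\begin{cases}\pm\Theta_\infty(Re^{i\theta})(\tau/c)
&\text{if}\ Re^{i\theta}=\xi^\pm,\\0&\text{otherwise.}\end{cases}$$
In particular, $R$ is the only positive number for which
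$\{R^{-\lambda_k}\ell_k\}$ is bounded and does not tend to $0$. Thus,
$\{\ell_k\}$ determines $R$, and then the last formula determines $\tau/c$ up
to its sign.
\end{proof}

It remains to exclude the limits with $\nu=0$ and the lines that miss the
origin. This is done by continuity in the scale, as in \cite{DO03}, and
requires no assumption on the lower density of $E$.

\begin{proof}[Proof of Theorem \ref{structure}]
By Lemma \ref{laws}, we may apply Lemma \ref{blow} to the conservation laws
given by $\{\omega_k\}_{k\ge0}$. Let $g:=g_0$. Fix a point $x$ with
$g(x)\ne0$ at which the conclusions of Lemmas \ref{gmt}(i) and \ref{blow}
hold. By Proposition \ref{rigid} with $\ell_k:=g_k(x)$, every limit of
$\sigma_{x,r}$ along a sequence $r\to0$ is either $0$ or $c\,\ch^1|_\Sigma$.
Here $c$ and the direction of the line $\Sigma$ do not depend on the sequence.

Let
$$m(r):=\int(1-|y|)_+\,d\sigma_{x,r}(y)\quad\text{and}\quad
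M(d):=c\int_\rr\big(1-\sqrt{d^2+s^2}\big)_+\,ds.$$
The function $m$ is continuous, $rm(r)$ is nondecreasing, and
$\limsup_{r\to0}m(r)>0$. The function $M$ is strictly decreasing on $[0,1]$
and vanishes on $[1,\infty]$. If $\sigma_{x,r_j}\to\nu$, then
\begin{equation}\label{scale}
m(\lambda r_j)\to M(d/\lambda)\quad\text{for every}\ \lambda>0,
\end{equation}
where $d$ is the distance from the origin to $\supp\nu$, with $d:=\infty$ if
$\nu=0$.

We claim that $m(r)$ converges as $r\to0$. If not, choose $s'$ and $s$ with
$$\liminf_{r\to0}m(r)<s'<s<\limsup_{r\to0}m(r).$$
By \eqref{scale}, $0<s<M(0)$. Take $r_j'\to0$ with $m(r_j')<s'$, and let $r_j$
be the largest $r<r_j'$ with $m(r)=s$. Then $m\le s$ on $[r_j,r_j']$. Since
$rm(r)$ is nondecreasing, $r_j'\ge\lambda r_j$ with $\lambda:=s/s'>1$. Pass to
a subsequence along which $\sigma_{x,r_j}$ converges. By \eqref{scale},
$M(d)=s$, so $0<d<1$. But \eqref{scale} also gives $M(d/\lambda)\le s$, which
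contradicts the strict monotonicity of $M$. This proves the claim.

The limit of $m$ is positive. By \eqref{scale}, for every limit measure,
$M(d/\lambda)$ is positive and independent of $\lambda$. This forces $d=0$.
Therefore, $\sigma_{x,r}$ converges to $c\,\ch^1|_\Sigma$, where $\Sigma$ is
the line through the origin with the prescribed direction. By Lemma
\ref{gmt}(ii), the set $\{g\ne0\}$ is rectifiable. If $E$ is purely
unrectifiable, this set is $\ch^1$-null, and $\Delta_pu=0$ in $U$.
\end{proof}

\subsection{Proof of Theorem \ref{cantor}}\label{s2}

In higher dimensions, we use only the rows of the stress tensor,
$$T_i(\xi):=|\xi|^{p-2}\xi_i\,\xi-\frac1p|\xi|^p\mathbf e_i,
\qquad i\in\{1,\ldots,n\},$$
where $\{\mathbf e_i\}$ is the standard basis.

\begin{lemma}\label{stress}
If $v$ is locally Lipschitz and $\Delta_pv$ equals a constant $c$ in an open
set, then $\dv T_i(\nabla v)=c\,\p_iv$ there. In particular, each $T_i$ is a
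conservation law.
\end{lemma}

\begin{proof}
By convexity, $v$ minimizes $\int(|\nabla v|^p/p+cv)$ among its compactly
supported perturbations. Let $\psi$ be a test function. Compare $v$ with
$v\circ({\rm id}+s\psi\mathbf e_i)^{-1}$, change variables, and differentiate
at $s=0$. This gives $\int[-T_i(\nabla v)\cdot\nabla\psi+cv\,\p_i\psi]=0$.
\end{proof}

As in Vitushkin's example \cite{V59}, we use a Cantor construction in which
the number of pieces grows from one generation to the next.

\begin{proof}[Proof of Theorem \ref{cantor}]
Let $l_0:=1$ and $l_j:=l_{j-1}(j+1)^{-n/(n-1)}$ for $j\in\nn$. Generation $0$
consists of the closed unit cube. To obtain generation $j$, divide each cube
of generation $j-1$ into $(j+1)^n$ equal cells, and keep in each cell the
concentric closed cube of side $l_j$. Generation $j$ then consists of
$l_j^{1-n}$ disjoint cubes. Let $E$ be the resulting Cantor set. These
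coverings show that $c:=\ch^{n-1}(E)<\infty$.

Let $\mu$ be the probability measure on $E$ giving mass $l_j^{n-1}$ to each
cube of generation $j$. If $l_j\le r\le l_{j-1}$, then counting cells gives
$$\mu(B(x,r))\ls\Big(1+\frac{(j+1)r}{l_{j-1}}\Big)^nl_j^{n-1}
\ls l_j^{n-1}+\frac{r^n}{l_{j-1}}\ls r^{n-1}.$$
Hence $c>0$. The portions of $E$ in the cubes of one generation are translates
of each other, so $\sigma:=\ch^{n-1}|_E=c\mu$.

Let $u$ be Lipschitz on an open set $U\supset E$ and $p$-harmonic in
$U\setminus E$. Apply Lemma \ref{blow} with $\Phi_i:=T_i$ for $1\le i\le n$,
and fix $x\in E$ at which its conclusion holds. Take $r_j:=l_j$, and let $Q_j$
be the cube of generation $j$ containing $x$. Along a subsequence, the unit
cubes $(Q_j-x)/l_j$ converge to a cube $Q$. Each of their $(j+2)^n$ cells has
$\sigma_{x,l_j}$-measure $c(j+2)^{-n}$. Thus, in the interior of $Q$, the limit
$\nu$ is $c$ times Lebesgue measure. There we have
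$$\Delta_pv=cg_0(x)\quad\text{and}\quad\dv T_i(\nabla v)=cg_i(x).$$
By Lemma \ref{stress}, $g_0(x)\p_iv=g_i(x)$ for each $i$. If $g_0(x)\ne0$, then
$v$ is affine in $Q$, which contradicts the first equation. So $g_0=0$
$\sigma$-almost everywhere, and $u$ is $p$-harmonic in $U$.
\end{proof}

\section{Applications}\label{appl}

We now specialize Theorems \ref{denjoy}, \ref{structure}, and \ref{cantor}.

\subsection{$p$-Harmonic Functions in the Plane}

\begin{theorem}\label{vit}
Let $p\in(1,\infty)$. Let $E\subset\rr^2$ be a compact set of finite length
or, more generally, a compact set that is a countable union of compact sets
of finite length. Then $E$ is removable for Lipschitz $p$-harmonic functions
if and only if $E$ is purely unrectifiable.
\end{theorem}

\begin{proof}
Necessity follows from Theorem \ref{denjoy} with any $\xi_0\ne0$. For
sufficiency, let $E=\bigcup_jE_j$, with each $E_j$ compact and of finite
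length. Let $u$ be Lipschitz on $U\supset E$ and $p$-harmonic in
$U\setminus E$, and let $F\subset E$ be the support of $\Delta_pu$. Suppose
that $F\ne\emptyset$. By Baire's theorem, there are an open set $V\subset U$
and an index $j$ with $\emptyset\ne F\cap V\subset E_j$. Theorem
\ref{structure}, applied to $F\cap V$, shows that $u$ is $p$-harmonic in $V$.
This contradicts the definition of $F$.
\end{proof}

\begin{remark}
For these sets, removability does not depend on $p$. For instance, the
four-corner Cantor set has positive length and is removable for every $p$.
\end{remark}

\subsection{$p$-Harmonic Functions in Higher Dimensions}

\begin{theorem}\label{high}
Let $p\in(1,\infty)$ and let $E\subset\rn$ be compact and rectifiable. Then
$E$ is removable for Lipschitz $p$-harmonic functions if and only if
$\ch^{n-1}(E)=0$.
\end{theorem}

\begin{proof}
If $\ch^{n-1}(E)=0$, apply Lemma \ref{painleve}. Otherwise, $E$ is not purely
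unrectifiable, and Theorem \ref{denjoy} applies.
\end{proof}

\begin{remark}
Thus, the criterion of Kilpel\"ainen and Zhong extends to $\alpha=1$ for
rectifiable sets. By Theorem \ref{cantor}, it fails at $\alpha=1$ for general
sets, for every $n\ge2$ and every $p\in(1,\infty)$.
\end{remark}

\subsection{Minimal Graphs}

The minimal surface equation corresponds to $\ba(\xi):=\xi/\sqrt{1+|\xi|^2}$,
which satisfies Assumption \ref{ell} with $\xi_0=0$. The following is
therefore a special case of Theorem \ref{denjoy}.

\begin{theorem}\label{minimal}
Let $E\subset\rn$ be compact and rectifiable, with $\ch^{n-1}(E)>0$. For every
$\gamma>0$, there exists a function on $\rn$ with Lipschitz constant at most
$\gamma$ that solves the minimal surface equation in $\rn\setminus E$ but not
in $\rn$.
\end{theorem}

\begin{remark}
De Giorgi and Stampacchia \cite{DS65} proved that compact $\ch^{n-1}$-null
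sets are removable for all solutions of this equation. By Theorem
\ref{minimal}, their condition is also necessary for rectifiable sets, even
if only solutions of small slope are considered.
\end{remark}

\end{document}
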